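\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,graphicx}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Damping to the Rosenbluth--Hinton residual]{Linear damping of geodesic acoustic modes and the Rosenbluth--Hinton residual in a tokamak}
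\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider axisymmetric solutions of the collisionless electrostatic gyrokinetic equations on a tokamak flux surface where the field strength has non-degenerate critical points. We prove that the potential of every solution with finite free energy converges to the Rosenbluth--Hinton residual, for any aspect ratio and any radial wavelength. In particular, no geodesic acoustic mode is undamped. We also show that the damping is not exponential: for Maxwellian data the sharp rate is $\exp(-(\kappa_*+o(1))t^{2/3})$, with an explicit constant $\kappa_*$ determined by the orbits near the separatrices.
\end{abstract}

\section{Introduction}

Zonal flows regulate turbulent transport in magnetically confined plasmas \cite{DIIH}. Their collisionless relaxation is a basic problem of gyrokinetic theory and a standard benchmark for gyrokinetic codes.

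\subsection{The linearized gyrokinetic system}

Fix a flux surface of an axisymmetric field $I\nabla\zeta+\nabla\zeta\times\nabla\psi$. Let $\ell\in\T$ be the arc length along a field line over one poloidal turn, and let $B(\ell)$ be the field strength. The plasma consists of $N$ Maxwellian species with thermal speeds $u_s>0$. A velocity is described by the cosine $\xi\in[-1,1]$ of the pitch angle and by the speed $v$ in units of $u_s$. We let $v$ range over $\R$ and identify $(\xi,v)$ with $(-\xi,-v)$.

Perturbations proportional to $e^{ik\psi}$, $k\ne0$, satisfy (see \cite{RH,Mon,RP})
\begin{equation}\label{GK}
\left\{\begin{aligned}
&\pa_th_s+u_svXh_s+iu_sv^2X(\beta_s\xi)\,h_s=J_s\,\pa_t\phi,\qquad 1\le s\le N,\\
&(1+\cE)\phi=\sum_sw_s\iint J_sh_s\,\frac{d\xi}{2}\,d\mu(v),
\end{aligned}\right.
\end{equation}
where
\[
X=\xi\pa_\ell-\frac{B'}{2B}(1-\xi^2)\pa_\xi,\qquad J_s=J_0\big(v\rho_s\sqrt{1-\xi^2}\big),\qquad d\mu=\frac{v^2e^{-v^2/2}}{\sqrt{2\pi}}\,dv .
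\]
Here $\phi(t,\ell)$ is the potential, $h_s(t,\ell,\xi,v)$ is the normalized non-adiabatic part of the distribution function, $J_0$ is the Bessel function, and the weights $w_s>0$ sum to $1$. If $\Omega_s(\ell)$ is the gyrofrequency, then $\beta_s=kIu_s/\Omega_s$ and $\rho_s=|k\nabla\psi|u_s/|\Omega_s|$ measure the orbit width and the Larmor radius. With $\langle\phi\rangle=\int\phi B^{-1}d\ell/\int B^{-1}d\ell$ the surface average, $\cE\phi=\tau_e(\phi-\langle\phi\rangle)$ describes adiabatic electrons, while $\cE=0$ if all species are kinetic.

Let $\cK=L^2(\T)$ and $\cY=L^2(\T\times[-1,1])$, with squared norms $\langle|\phi|^2\rangle$ and $\langle\frac12\int|y|^2d\xi\rangle$. Throughout the paper we assume the following.

\smallskip
\noindent\textbf{(H)} \emph{$B\in C^3(\T)$ is positive and its critical points are non-degenerate. The functions $\beta_s,\rho_s\in C^1(\T)$ are real, $\beta_s$ has no zero and $\rho_s>0$. The operator $\cE$ is bounded, self-adjoint and nonnegative on $\cK$.}
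\smallskip

Let $\cH$ be the space of tuples $f=(f_s)$, even in $(\xi,v)$, with $\|f\|^2=\sum_sw_s\int\|f_s(v)\|_\cY^2\,d\mu<\infty$. The flow of $X$ preserves $B^{-1}d\ell\,d\xi$. Hence $P=-iX$ is self-adjoint on $\cY$, and $Lf=(u_svPf_s)_s$ is self-adjoint on $\cH$. We write $\Pi$ for the average over the orbits of $X$, which is the orthogonal projection onto $\ker P$ in $\cY$ and onto $\ker L$ in $\cH$. Set
\[
f_s=e^{iv\beta_s\xi}h_s,\qquad j_s=e^{iv\beta_s\xi}J_s,\qquad \cJ:\cK\to\cH,\quad\cJ\phi=(j_s\phi)_s .
\]
Then \eqref{GK} becomes
\begin{equation}\label{GK2}
\pa_t(f-\cJ\phi)+iLf=0,\qquad(1+\cE)\phi=\cJ^*f .
\end{equation}
The operator $\cJ^*\cJ$ is multiplication by $\Gamma=\sum_sw_s\Gamma_s$, where $\Gamma_s=\iint J_s^2\frac{d\xi}2d\mu$. By (H), $\delta\le\Gamma\le1-\delta$ for some $\delta>0$. Therefore
\[
\Lambda:=1+\cE-\Gamma,\qquad \cD_0:=1+\cE-\cJ^*\Pi\cJ,\qquad M:=1-\cJ(1+\cE)^{-1}\cJ^*
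\]
are all bounded below by $\delta$. Since $Mf=f-\cJ\phi$, the solution of \eqref{GK2} is $f(t)=e^{-itA}f(0)$, where $A=M^{-1}L$ is self-adjoint for the free energy $(Mf,f)$.

System \eqref{GK} supports oscillations known as geodesic acoustic modes \cite{WJD}. Rosenbluth and Hinton \cite{RH} predicted that, once these have been Landau damped, the potential settles at a non-zero residual. Their calculation was extended to shaped surfaces and short wavelengths in \cite{XC,Mon,RP}. These works expand in low frequency and read off the limit from the Laplace transform at the origin; see \cite[(40)]{Mon}. This presupposes that the limit exists. Damping rates have been computed from approximate dispersion relations in asymptotic regimes \cite{SW,QCZ}. To our knowledge, the convergence itself has not been proved for any toroidal geometry.

On the mathematical side, Landau damping is well understood near homogeneous equilibria \cite{MV}, and the linear theory extends to uniform magnetic fields \cite{BW}. When particles are trapped, a central difficulty is to exclude eigenvalues embedded in the continuous spectrum. For one-dimensional Vlasov models this has been done for small periods \cite{Des,HM}. Other results assume a Penrose-type condition \cite{FHR} or take data in the absolutely continuous subspace \cite{Wed}.

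\smallskip
\noindent\textbf{Notations:} $\C_+$ is the open upper half-plane, and $\wh E(\om)=\int_0^\infty e^{i\om t}E(t)\,dt$. Inner products are written $(\cdot,\cdot)$. Constants $c,C$, and those implicit in $\lesssim$ and $\sim$, may depend on the coefficients of \eqref{GK}. We put $u_*=\min_su_s$.

\subsection{Convergence to the residual and the sharp rate}

The first theorem establishes the prediction of \cite{RH}.

\begin{theorem}[Damping to the residual]\label{thm1}
Assume (H). Let $(f,\phi)$ solve \eqref{GK2} with $f(0)\in\cH$, and set
\begin{equation}\label{res}
g_0=f(0)-\cJ\phi(0),\qquad\phi_\infty=\cD_0^{-1}\cJ^*\Pi g_0 .
\end{equation}
Then
\begin{equation}\label{st}
\|\phi-\phi_\infty\|_{L^2(\R;\cK)}\le C\|f(0)\|,\qquad\lim_{t\to\pm\infty}\|\phi(t)-\phi_\infty\|=0 .
\end{equation}
Moreover, $A$ has no non-zero eigenvalue and no singular continuous spectrum.
\end{theorem}

\begin{remark}
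No smallness or spectral assumption is made. There may be several magnetic wells, and the bounce period need not be monotone.
\end{remark}

To describe the rate, note that $\la=(1-\xi^2)/B$ is constant along $X$. Call $\la_c=1/B(\ell_c)$ a \emph{critical level} if $B'(\ell_c)=0$. Off these levels every orbit is closed. Let $T$ be its period and $\Delta$ the distance from $\la$ to the critical levels. We define
\begin{equation}\label{kappa}
\vartheta=\limsup_{\Delta\to0}\frac{T}{|\log\Delta|},\qquad\kappa_*=\frac32\Big(\frac{\pi u_*}{\vartheta}\Big)^{2/3}.
\end{equation}
Lemma \ref{period} computes $\vartheta\in(0,\infty)$. If $B$ has a single local maximum $\ell_*$, then
\[
\kappa_*=\frac32\Big(\frac{\pi u_*\gamma}{2}\Big)^{2/3},\qquad\gamma=\Big(\frac{|B''(\ell_*)|}{2B(\ell_*)}\Big)^{1/2}.
\]

Here is the heuristic behind \eqref{kappa}. Ignore the self-consistent field. The orbits of period $T$ then contribute at most $\exp(-\frac12(2\pi u_*t/T)^2)$ after integration against the Maxwellian. At a maximum of $B$, they occupy a range of pitch angles of size $e^{-T/2\vartheta}$. The product is largest for $T\sim t^{2/3}$, where it equals $e^{-\kappa_*t^{2/3}}$. A similar balance, with distance in place of time, occurs in Landau's boundary value problem \cite{Lan}. The second theorem shows that the self-consistent field changes neither the power nor the constant.

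We call a tuple $j'=(j_s')$, even in $(\xi,v)$, an \emph{amplitude} if
\[
j'_s=\sum_{a\ge0}v^ap'_{s,a}(\ell,\xi),\qquad\|p'_{s,a}\|_{L^\infty}\le CR^a/a!
\]
for some $C,R$. Products of amplitudes are amplitudes. Examples are $J_s$, $e^{iv\beta_s\xi}$ and polynomials in $v\xi$ and $v^2$.

\begin{theorem}[Sharp rate]\label{thm2}
Assume (H).
\begin{enumerate}
\item Let $h_s(0)=j_s'n$, where $j'$ is an amplitude and $n\in\cK$. For every $c<\kappa_*$,
\[
\|\phi(t)-\phi_\infty\|\le C_{c,j'}\,e^{-ct^{2/3}}\|n\|,\qquad t\ge0 .
\]
\item For $\phi_0\in\cK$ take the Maxwellian data with initial potential $\phi_0$, namely
\begin{equation}\label{data}
h_s(0)=J_s\,\Gamma^{-1}(1+\cE)\phi_0,
\end{equation}
and write $S(t)\phi_0=\phi(t)-\phi_\infty$. Then
\[
\limsup_{t\to\infty}\,t^{-2/3}\log\|S(t)\|_{\cK\to\cK}=-\kappa_* .
\]
The same equality holds for $\|S(t)\phi_0\|$, for all $\phi_0$ in a dense $G_\delta$ subset of $\cK$.
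\end{enumerate}
\end{theorem}

At long wavelengths the limit takes its classical form.

\begin{corollary}[The Rosenbluth--Hinton formula]\label{cor}
Let $N=1$ and $\cE\phi=\tau_e(\phi-\langle\phi\rangle)$ with $\tau_e>0$. Let $\beta=kI/B$ and $\rho=k|\nabla\psi|/B$ satisfy (H), with $I$ constant and $k>0$. Take the data \eqref{data} with $\phi_0=1$. Then, in $\cK$,
\[
\lim_{k\to0}\lim_{t\to\infty}\phi(t)=\Big(1+\frac{I^2\,Y}{\langle|\nabla\psi|^2/B^2\rangle}\Big)^{-1},\qquad
Y=\langle B^{-2}\rangle-\frac32\int_0^{1/\max B}\frac{d\la}{\langle B/\sqrt{1-\la B}\rangle}.
\]
\end{corollary}

For circular surfaces with small inverse aspect ratio $\varepsilon$ and safety factor $q$, this expression was evaluated in \cite{RH} to be approximately $(1+1.6\,q^2/\sqrt\varepsilon)^{-1}$.

\begin{remark}
Theorem \ref{thm2} concerns $t\to\infty$ at fixed $k$. It is compatible with a long phase of exponential decay at the rates of \cite{SW,QCZ}. We do not claim the lower bound for a prescribed datum such as $\phi_0=1$. Electromagnetic perturbations are not treated. Neither are general stellarators, where algebraic decay is predicted \cite{HMKX}.
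\end{remark}

\begin{remark}
The table compares some linear damping results in the presence of trapped particles.
\begin{center}
\resizebox{\textwidth}{!}{
\begin{tabular}{|l|l|l|c|}
\hline
Model&Restriction&Decay&Reference\\\hline
1D Vlasov--Poisson&small period&no rate&\cite{Des}\\\hline
1D Vlasov--Poisson&small period&in time average&\cite{HM}\\\hline
Vlasov--HMF&Penrose-type condition&algebraic&\cite{FHR}\\\hline
1D Vlasov--Poisson&absolutely continuous data&no rate&\cite{Wed}\\\hline
Gyrokinetics&(H)&$e^{-(\kappa_*+o(1))t^{2/3}}$, sharp&Theorems \ref{thm1}, \ref{thm2}\\\hline
\end{tabular}}
\end{center}
\end{remark}

\subsection{Outline of the paper}

Section 2 reduces \eqref{GK2} to an operator $\cD(\om)$ on $\cK$. Section 3 proves that $\cD(\om)^{-1}$ is bounded up to the real axis. We argue by contradiction and compactness, and deduce \eqref{st} by Plancherel's theorem. This scheme was used for the Rayleigh equation by Wei, Zhang and Zhao \cite{WZZ}, and for ideal MHD by Liu, Masmoudi, Zhai and Zhao \cite{LMZZ}. The main new step is the exclusion of real modes. We pass to the separatrix in the resonance conditions, show that a mode must vanish at the global maxima of $B$, and propagate this along the separatrix. Section 4 proves the two theorems. The appendices contain the estimates on the orbits, a Wiener-type lemma and the proof of Corollary \ref{cor}.

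\section{The Laplace transform and the dispersion operator}

For $\om\in\C_+$, the Laplace transform of \eqref{GK2} reads
\begin{equation}\label{lap}
i(L-\om)\wh f=g_0-i\om\cJ\wh\phi .
\end{equation}
Solving for $\wh f$ and applying $\cJ^*$, we find $\cD(\om)\wh\phi=-i\cJ^*(L-\om)^{-1}g_0$, where
\begin{equation}\label{D}
\cD(\om):=1+\cE+\om\cJ^*(L-\om)^{-1}\cJ=\Lambda+\cJ^*L(L-\om)^{-1}\cJ .
\end{equation}
In terms of the free response $G(t):=\cJ^*e^{-itL}(1-\Pi)\cJ$, this is
\begin{equation}\label{DG}
\cD(\om)=\cD_0+i\om\wh G(\om).
\end{equation}
By \eqref{res}, $f_\infty:=\Pi(g_0+\cJ\phi_\infty)$ is a stationary solution with potential $\phi_\infty$, and
\[
M(f(0)-f_\infty)=(1-\Pi)(g_0+\cJ\phi_\infty).
\]
Thus $f_\infty$ is the projection of $f(0)$ onto $\ker A=\ker L$ for the free energy. Applying the above to $f-f_\infty$ gives the representation formula
\begin{equation}\label{rep}
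\cD(\om)\,\wh{(\phi-\phi_\infty)}(\om)=\wh F(\om),\qquad F(t)=\cJ^*e^{-itL}(1-\Pi)(g_0+\cJ\phi_\infty).
\end{equation}

The integral formula for $J_0$ gives
\begin{equation}\label{jint}
j_s=\frac1{2\pi}\int_0^{2\pi}e^{iv(\beta_s\xi+\rho_s\sqrt{1-\xi^2}\sin\alpha)}d\alpha=\sum_{a\ge0}v^ap_{s,a},\qquad|p_{s,a}|\le\frac{R^a}{a!}.
\end{equation}
Here $p_{s,0}=1$, and each $p_{s,a}$ is a polynomial in $\xi$ with $C^1$ coefficients.

For amplitudes $j',j''$ with multiplication operators $\cJ',\cJ'':\cK\to\cH$, set $G[j',j''](t)=\cJ'^*e^{-itL}(1-\Pi)\cJ''$. We say that $j'$ has \emph{weight} $\sigma\ge0$ if $\|e^{\sigma T}p'_{s,a}\|_{\cK\to\cY}\le CR^a/a!$ for some $C,R$. By Lemma \ref{weight}, every amplitude has every weight $\sigma<1/(4\vartheta)$.

\begin{lemma}\label{free}
Let $j',j''$ have weights $\sigma',\sigma''$ with $\sigma=\sigma'+\sigma''>0$. For every integer $l\ge0$ and every $c<\frac32(2\pi u_*\sigma)^{2/3}$,
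\begin{equation}\label{freebd}
\|(t\pa_t)^lG[j',j''](t)\|\le C_{l,c}\,e^{-c|t|^{2/3}},\qquad t\ne0 .
\end{equation}
In particular, \eqref{freebd} holds for all amplitudes and all $c<\kappa_*$. Moreover, $G(t)$ is compact for $t\neq0$.
\end{lemma}

\begin{proof}
Expanding both amplitudes, we have
\begin{equation}\label{exp}
G[j',j''](t)=\sum_sw_s\sum_{a,b}(p'_{s,a})^*F_{a+b}(u_stP)(1-\Pi)p''_{s,b},
\end{equation}
where, by a shift of contour,
\[
F_m(y)=\int v^me^{-ivy}d\mu=\frac{e^{-y^2/2}}{\sqrt{2\pi}}\int_\R(v-iy)^{m+2}e^{-v^2/2}dv .
\]
The function $(y\pa_y)^lF_m$ is a combination of the $y^iF_{m+i}$ with $i\le l$. Hence for $\epsilon>0$,
\[
|(y\pa_y)^lF_m(y)|\le C_{l,\epsilon}^{m+1}\sqrt{m!}\;e^{-(1-\epsilon)y^2/2}.
\]
The function $T$ commutes with $P$ and $\Pi$. On an orbit of period $T$, the non-zero eigenvalues of $P$ have modulus at least $2\pi/T$. Also,
\[
\min_{T>0}\Big(\sigma T+\frac{x^2}{2T^2}\Big)=\frac32(\sigma x)^{2/3}.
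\]
We insert the weights in \eqref{exp} and take $x=2\pi\sqrt{1-\epsilon}\,u_*|t|$. For small $\epsilon$, the $(a,b)$ term of $(t\pa_t)^lG[j',j'']$ has norm at most
\[
\frac{C^{a+b+1}\sqrt{(a+b)!}}{a!\,b!}\,e^{-c|t|^{2/3}} .
\]
These bounds are summable, which proves \eqref{freebd}.

Compactness follows from velocity averaging \cite{GLPS}, which is elementary here. For $y\in D(P)$ and $\chi\in C_c^\infty((-1,1)\setminus\{0\})$,
\[
\pa_\ell\int\chi y\,d\xi=\int\frac\chi\xi Xy\,d\xi-\frac{B'}{2B}\int\pa_\xi\Big(\frac{(1-\xi^2)\chi}{\xi}\Big)y\,d\xi\in L^2(\T).
\]
So $y\mapsto\int\chi y\,d\xi$ is compact from $D(P)$ to $\cK$. Such $\chi$ are dense in $L^2(-1,1)$, hence $p_{s,a}^*(P-i)^{-1}$ is compact. For $j'=j''=j$ and $t\ne0$, each term of the norm convergent series \eqref{exp} is therefore compact.
\end{proof}

It follows that $\wh G$ is compact and norm continuous on $\overline{\C_+}$. We use \eqref{DG} to define $\cD(\om)$ for real $\om$.

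Let $\fM$ be the algebra of holomorphic maps $m:\C_+\to\mathcal B(\cK)$ such that $(\om\pa_\om)^lm$ is bounded for every $l\ge0$. If $m\in\fM$ has a bounded inverse, then $m^{-1}\in\fM$.

\begin{lemma}\label{symbol}
Let $E:(0,\infty)\to\mathcal B(\cK)$ be smooth, with $(t\pa_t)^lE$ bounded for every $l$. Then $\om\wh E\in\fM$. If $\|E(t)\|\to0$ as $t\to0$, then $\|\om\wh E(\om)\|\to0$ as $|\om|\to\infty$. If every $(t\pa_t)^lE$ is integrable, then $\wh E\in\fM$.
\end{lemma}

\begin{proof}
Let $K\ge1$. Split the integral with a smooth cut-off at $t\sim K/|\om|$, and integrate twice by parts in the outer piece. This gives
\[
\|\om\wh E(\om)\|\le2K\sup_{t\le2K/|\om|}\|E(t)\|+C/K .
\]
All claims follow from this bound and the identity $\om\pa_\om\wh E=-\wh E-\wh{t\pa_tE}$.
\end{proof}

In particular, $\cD$ and all the $\wh G[j',j'']$ belong to $\fM$.

\section{Uniform estimates and limiting absorption principle}

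The two theorems rest on the next proposition.

\begin{proposition}\label{LAP}
The operator $\cD(\om)$ is invertible for every $\om\in\overline{\C_+}$, and
\[
\sup_{\om\in\overline{\C_+}}\|\cD(\om)^{-1}\|<\infty .
\]
\end{proposition}

Suppose that $\|\phi_n\|=1$ and $\cD(\om_n)\phi_n\to0$. We shall show that $\om_n$ cannot tend to infinity, and that $\cD(\om)$ has no kernel at a finite limit point. The hardest case is a real limit point $\om\ne0$.

\subsection{High frequencies}

The operator $\om\wh G(\om)$ is not small for large $\om$, because the field equation in \eqref{GK} is not smoothing. We compare it with its analogue in a straight magnetic field.

\begin{lemma}\label{high}
There are $c,\om_1>0$ such that $\|\cD(\om)\phi\|\ge c\|\phi\|$ whenever $\om\in\overline{\C_+}$ and $|\om|\ge\om_1$.
\end{lemma}

\begin{proof}
Define $\cN_s:\cK\to L^2(\T,d\ell)$ by $\cN_s\phi=(\int B^{-1}d\ell)^{-1/2}\sqrt{\Gamma_s/B}\,\phi$, so that $\cN_s^*\cN_s=\Gamma_s$. Put
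\[
G^0(t)=\sum_sw_s\cN_s^*e^{u_s^2t^2\pa_\ell^2/2}\cN_s .
\]
We first show that
\begin{equation}\label{short}
\|\cJ^*e^{-itL}\cJ-G^0(t)\|\to0\qquad\text{as }t\to0^+ .
\end{equation}

It suffices to treat one species with $u_s=1$. In the variables $v_\parallel=v\xi$ and $v_\perp=|v|\sqrt{1-\xi^2}$, the velocity measure is $(2\pi)^{-1/2}e^{-v^2/2}v_\perp dv_\perp dv_\parallel$, and the flow of $vX$ is
\[
\dot\ell=v_\parallel,\qquad\dot v_\parallel=-\frac{B'}{2B}v_\perp^2,\qquad\dot v_\perp=\frac{B'}{2B}v_\parallel v_\perp .
\]
Inserting a smooth cut-off to $|v|\le2V$, equal to $1$ for $|v|\le V$, changes $\cJ^*e^{-itL}\cJ$ by at most $\mu(|v|>V)$ in norm. Write the position at time $-t$ as $\ell-tU$. As $t\to0$, we have $U\to v_\parallel$ in $C^1$ on compact sets. For small $t$ we may thus use $U$ in place of $v_\parallel$ as a variable of integration. The truncated operator takes the form
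\begin{equation}\label{form}
\phi\mapsto\int k(t,\ell,U)\,\phi(\ell-tU)\,dU,
\end{equation}
where $k$ is supported in $|U|\le3V$ and converges uniformly as $t\to0$.

Any operator of the form \eqref{form} has norm at most $C\int\sup_\ell|k|\,dU$. In this norm on kernels, $k(0,\ell,U)$ tends to $(2\pi)^{-1/2}\Gamma_s(\ell)e^{-U^2/2}$ as $V\to\infty$. The operator $G^0(t)$ is also of the form \eqref{form}, with kernel
\[
(2\pi)^{-1/2}\sqrt{\Gamma_sB}(\ell)\,\sqrt{\Gamma_s/B}(\ell-tU)\,e^{-U^2/2},
\]
and this has the same limit as $t\to0$. This proves \eqref{short}.

By \eqref{short} and Lemma \ref{symbol}, $\|\cD(\om)-\cD^0(\om)\|\to0$ as $|\om|\to\infty$, where
\[
\cD^0(\om):=1+\cE+i\om\wh{G^0}(\om)=\Lambda+\sum_sw_s\cN_s^*\,W\Big(\frac{\om}{u_s|\pa_\ell|}\Big)\cN_s .
\]
Here $W(\infty)=0$, and for $z\in\C_+$,
\[
W(z)=\int_0^\infty te^{izt-t^2/2}dt=\frac1{\sqrt{2\pi}}\int_\R\frac{y^2e^{-y^2/2}}{y^2-z^2}\,dy .
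\]
The function $W$ is continuous on $\overline{\C_+}\cup\{\infty\}$ and positive on $i[0,\infty)$. If $\re z>0$, then $\im W(z)>0$; for real $z$ this is the formula $\im W=\sqrt{\pi/2}\,ze^{-z^2/2}$. As in Penrose's criterion \cite{Pen}, it follows that $\im W>0$ on the compact subset of the closed first quadrant where $\re W\le-\delta/2$. So there is $K$ with $\re W+K\im W\ge-\delta/2$ on the whole quadrant. For $\re\om\ge0$ we obtain
\[
\re\big[(1-iK)(\cD^0(\om)\phi,\phi)\big]\ge(\Lambda\phi,\phi)-\tfrac\delta2(\Gamma\phi,\phi)\ge\tfrac\delta2\|\phi\|^2 .
\]
The case $\re\om\le0$ is symmetric, since $W(-\bar z)=\overline{W(z)}$.
\end{proof}

\subsection{Absence of real modes}\label{real}

In this subsection we fix $\om\in\R\setminus\{0\}$ and $\phi\in\cK$ with $\cD(\om)\phi=0$, and we prove that $\phi=0$. Only one species is needed, so we drop the index $s$ and put $\varpi=\om/u_s$.

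Let $\la_0=1/\max B$. For $0<\la<\la_0$, the orbit $\xi=\xi_\la(\ell):=\sqrt{1-\la B}$ goes around $\T$. Its time parameter is $\tau_\la(\ell)=\int^\ell\xi_\la^{-1}d\ell'$, and its frequencies are $\nu_n=2\pi n/T(\la)$. On this orbit $j$ equals
\[
j_\la(v,\ell)=e^{iv\beta\xi_\la}J_0\big(v\rho\sqrt{\la B}\big).
\]

\begin{lemma}\label{reso}
We have $\phi\in H^1(\T)$. For all $0<\la<\la_0$ and $n\in\Z\setminus\{0\}$,
\begin{equation}\label{reso1}
\int_\T e^{-i\nu_n\tau_\la(\ell)}\,\pa_\ell\big[j_\la(\varpi/\nu_n,\ell)\,\phi(\ell)\big]\,d\ell=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=\om+i\epsilon$. Taking the imaginary part of $z^{-1}(\cD(z)\phi,\phi)$ in \eqref{D} gives $\epsilon\|(L-z)^{-1}\cJ\phi\|^2\to0$ as $\epsilon\to0^+$. Set
\[
a_n(\la,v)=\int_\T e^{-i\nu_n\tau_\la}j_\la(v,\ell)\,\phi\,\frac{d\ell}{\xi_\la}.
\]
This function is continuous in $(\la,v)$ and bounded in $v$. Since $B^{-1}d\ell\,d\xi=\frac12d\tau\,d\la$, Parseval's identity on each orbit yields
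\[
\int_0^{\la_0}\frac{d\la}{T(\la)}\int_\R\frac{\epsilon\,|a_n(\la,v)|^2}{(u_sv\nu_n-\om)^2+\epsilon^2}\,d\mu(v)\to0 .
\]
The density of $\mu$ is positive at $\varpi/\nu_n\ne0$. By Fatou's lemma and continuity,
\begin{equation}\label{an}
a_n(\la,\varpi/\nu_n)=0\qquad\text{for }0<\la<\la_0,\ n\ne0 .
\end{equation}

Fix $\la$, and let $c_n[\,\cdot\,]$ denote Fourier coefficients in the variable $\tau_\la$. By \eqref{jint} and \eqref{an},
\[
c_n[\phi]=-\sum_{a\ge1}(\varpi/\nu_n)^a\,c_n[p_a\phi].
\]
Since $|n|\,|\varpi/\nu_n|^a\le|\varpi/\nu_1|^a$, we get $\|n\,c_n[\phi]\|_{\ell^2}\le e^{R|\varpi/\nu_1|}\|c_n[\phi]\|_{\ell^2}$. Thus $\phi\in H^1$, and \eqref{reso1} follows from \eqref{an} by integration by parts.
\end{proof}

As $\la\uparrow\la_0$, the frequencies $\nu_n$ become dense in $\R$, and \eqref{reso1} turns into a continuous family of conditions on the separatrix.

The global maxima of $B$ cut $\T$ into finitely many arcs. Parametrize one such arc $(\ell_-,\ell_+)$ by $\tau\in\R$ through $d\ell/d\tau=\xi_{\la_0}(\ell)$. Define
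\[
q(\tau)=\beta\xi_{\la_0},\qquad r(\tau)=\rho\sqrt{\la_0B},\qquad\varphi(\tau)=\phi(\ell(\tau)),
\]
and put $r_\pm=\rho(\ell_\pm)$, $\varphi_\pm=\phi(\ell_\pm)$, $\gamma_\pm^2=|B''(\ell_\pm)|/(2B(\ell_\pm))$ with $\gamma_\pm>0$.

Near $\ell_\pm$ we have $\xi_{\la_0}=\gamma_\pm|\ell-\ell_\pm|+O(|\ell-\ell_\pm|^2)$. So $e^{\gamma_\pm|\tau|}|\ell-\ell_\pm|$ has a positive limit as $\tau\to\pm\infty$. Using $H^1\subset C^{1/2}$, we find for $\pm\tau>0$ that
\begin{equation}\label{tails}
|q|+|r-r_\pm|\lesssim e^{-\gamma_\pm|\tau|},\qquad|\varphi-\varphi_\pm|\lesssim e^{-\gamma_\pm|\tau|/2}.
\end{equation}
Because $\beta(\ell_+)\neq0$, we also have
\begin{equation}\label{q0}
e^{\gamma_+\tau}q(\tau)\to q_0\ne0\qquad\text{as }\tau\to+\infty .
\end{equation}

\begin{lemma}\label{sep}
On each arc, and for every $\nu\in\R\setminus\{0\}$,
\begin{equation}\label{sep1}
\int_\R e^{-i\nu\tau}\,\pa_\tau\big[e^{ivq}J_0(vr)\,\varphi\big]\,d\tau=0,\qquad v=\varpi/\nu .
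\end{equation}
\end{lemma}

\begin{proof}
Let $I_i(\nu)$ be this integral for the $i$-th arc, with $\tau=0$ at an interior point $\ell_i$. Normalize $\tau_\la(\ell_1)=0$. By Lemma \ref{period}, the crossing of each global maximum takes a positive limiting fraction of the period as $\la\uparrow\la_0$. Hence $\tau_\la(\ell_i)/T(\la)\to\theta_i$, and the $\theta_i$ are distinct modulo $1$.

Choose $\la_l\uparrow\la_0$ and integers $n_l$ with $2\pi n_l/T(\la_l)\to\nu$. Along a subsequence, $\exp(-2\pi in_l\tau_{\la_l}(\ell_i)/T(\la_l))\to z_i$ with $|z_i|=1$. For fixed $m\in\Z$, use \eqref{reso1} with $\la=\la_l$ and $n=n_l+m$. We have
\[
|\pa_\ell\xi_\la|=\frac{\la|B'|}{2\sqrt{1-\la B}}\le C\qquad\text{for }\la<\la_0 .
\]
So the integrand is dominated by $C(|\phi|+|\phi'|)$, and it converges almost everywhere. In the limit,
\[
\sum_iz_ie^{-2\pi im\theta_i}I_i(\nu)=0\qquad\text{for all }m\in\Z .
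\]
A Vandermonde determinant shows that every $I_i(\nu)$ is zero.
\end{proof}

We now use \eqref{sep1} for fast particles, that is, for $v\to\infty$.

\begin{lemma}\label{vanish}
The function $\phi$ vanishes at every global maximum of $B$.
\end{lemma}

\begin{proof}
Each global maximum is the right endpoint of an arc, so it suffices to show $\varphi_+=0$. Let $v\to+\infty$ and $\nu=\varpi/v$. Write $j=e^{ivq}J_0(vr)$ and $j_\pm=J_0(vr_\pm)$. Integrating by parts on each half-line in \eqref{sep1}, we get
\begin{equation}\label{K}
j_+\varphi_+-j_-\varphi_-+i\nu(K_++K_-)=0,\qquad K_\pm=\int_{\pm\tau>0}e^{-i\nu\tau}(j\varphi-j_\pm\varphi_\pm)\,d\tau .
\end{equation}
Recall that $|J_0(x)|+|J_0'(x)|\lesssim x^{-1/2}$ and
\begin{equation}\label{bessel}
J_0(x)=\sqrt{\frac2{\pi x}}\,\Big(\cos\big(x-\tfrac\pi4\big)+O(x^{-1})\Big).
\end{equation}
As $r$ is bounded below, \eqref{tails} gives
\[
|j|\lesssim v^{-1/2},\qquad|j-j_\pm|\lesssim v^{-1/2}\min\{1,ve^{-\gamma_\pm|\tau|}\}\quad\text{for }\pm\tau>0 .
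\]
Set $\tau_\pm=\gamma_\pm^{-1}\log v$. Since $|e^{-i\nu\tau}-1|\lesssim|\tau|/v$, we obtain
\begin{equation}\label{K2}
K_\pm=\varphi_\pm\int_{0<\pm\tau<\tau_\pm}(j-j_\pm)\,d\tau+O(v^{-1/2})=O(v^{-1/2}\log v).
\end{equation}
By \eqref{K} and \eqref{bessel}, it follows that
\[
\varphi_+r_+^{-1/2}\cos\big(vr_+-\tfrac\pi4\big)-\varphi_-r_-^{-1/2}\cos\big(vr_--\tfrac\pi4\big)\to0 .
\]

Suppose that $\varphi_+\neq0$. A trigonometric polynomial that tends to zero vanishes identically, so $r_-=r_+$ and $\varphi_-=\varphi_+$. Then \eqref{K} says $K_++K_-=0$, and \eqref{K2} gives
\begin{equation}\label{K3}
\int_{-\tau_-}^{\tau_+}(j_+-j)\,d\tau=O(v^{-1/2}).
\end{equation}
Restrict $v$ to the sequence on which $vr_+-\pi/4\in2\pi\Z$. By \eqref{bessel},
\[
\sqrt{\frac{\pi vr_+}2}\,\re(j_+-j)\ge1-|\cos(vq)|-C|r-r_+|-\frac Cv .
\]
Since $r-r_+\in L^1(\R)$, \eqref{K3} shows that $\int_0^{\tau_+}(1-|\cos(vq)|)\,d\tau$ stays bounded. On the other hand, \eqref{q0} gives $vq(\tau_+-x)\to q_0e^{\gamma_+x}$ for each $x>0$. By Fatou's lemma, the lower limit of the same integral is at least
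\[
\int_0^\infty\big(1-|\cos(q_0e^{\gamma_+x})|\big)\,dx=\infty .
\]
This is a contradiction.
\end{proof}

\begin{lemma}\label{zero}
We have $\phi=0$.
\end{lemma}

\begin{proof}
Fix an arc. By Lemma \ref{vanish} and \eqref{tails}, $\varphi$ decays exponentially at both ends. So \eqref{sep1} becomes
\begin{equation}\label{sep2}
\int_\R e^{-i\nu\tau}e^{i\varpi q/\nu}J_0(\varpi r/\nu)\,\varphi\,d\tau=0,\qquad\nu\in\R\setminus\{0\}.
\end{equation}
Let $\sigma_*=\sup\{\sigma>0:e^{\sigma\tau}\varphi\in L^2(\R)\}>0$. By analytic continuation, \eqref{sep2} also holds for $0<\im\nu<\sigma_*$. Write $\mathcal F\varphi(\nu)=\int e^{-i\nu\tau}\varphi\,d\tau$.

We claim that $\sigma_*=\infty$. By \eqref{jint} and \eqref{tails},
\[
e^{ivq}J_0(vr)-J_0(vr_+)=\sum_{a\ge1}v^ae_a(\tau),\qquad|e_a(\tau)|\le\frac{CR^{a-1}}{(a-1)!}\min\{1,e^{-\gamma_+\tau}\}.
\]
Thus \eqref{sep2} reads
\[
J_0(\varpi r_+/\nu)\,\mathcal F\varphi(\nu)=-\sum_{a\ge1}(\varpi/\nu)^a\,\mathcal F(e_a\varphi)(\nu).
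\]
Suppose that $\sigma_*<\infty$. The right side is holomorphic in the strip $\sigma_*/2<\im\nu<\sigma_*+\gamma_+/2$, with bounded $L^2$ norms on horizontal lines. The factor $J_0(\varpi r_+/\nu)$ is bounded away from zero there, because $J_0(0)=1$ and all zeros of $J_0$ are real \cite[\S15.25]{Wat}. So $\mathcal F\varphi$ extends to this strip with the same bounds. By the Paley--Wiener theorem, $e^{\sigma\tau}\varphi\in L^2$ for some $\sigma>\sigma_*$, which is impossible.

Hence \eqref{sep2} holds on every line $\im\nu=\sigma>0$. By \eqref{jint}, it can be written as $\mathcal F\varphi=-\sum_{a\ge1}(\varpi/\nu)^a\mathcal F(p_a\varphi)$. Plancherel's theorem on this line gives
\[
\|e^{\sigma\tau}\varphi\|_{L^2}\le\big(e^{R|\varpi|/\sigma}-1\big)\|e^{\sigma\tau}\varphi\|_{L^2}.
\]
Taking $\sigma$ large, we get $\varphi=0$. The arcs cover $\T$ up to finitely many points.
\end{proof}

\subsection{Proof of Proposition \ref{LAP}}

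Suppose that $\om_n\in\overline{\C_+}$, $\|\phi_n\|=1$ and $\cD(\om_n)\phi_n\to0$. By Lemma \ref{high}, the sequence $\om_n$ is bounded. Along a subsequence, $\om_n\to\om$ and $\phi_n\rightharpoonup\phi$. Since $\wh G$ is compact and continuous,
\[
\cD_0\phi_n=\cD(\om_n)\phi_n-i\om_n\wh G(\om_n)\phi_n
\]
converges strongly. Thus $\phi_n\to\phi$ strongly, $\|\phi\|=1$ and $\cD(\om)\phi=0$.

The case $\om=0$ is excluded by $\cD_0\ge\delta$. If $\im\om>0$, then \eqref{D} gives
\[
\im\big[\om(\cD(\om)\phi,\phi)\big]=\im\om\,\big((\Lambda\phi,\phi)+\|L(L-\om)^{-1}\cJ\phi\|^2\big)>0,
\]
which is also impossible. The remaining case $\om\in\R\setminus\{0\}$ is excluded by Lemma \ref{zero}.

Therefore $\|\phi\|\le C\|\cD(\om)\phi\|$, uniformly on $\overline{\C_+}$. By \eqref{DG}, $\cD(\om)$ is Fredholm of index zero, so it is invertible. \qed

\section{Linear damping and the sharp rate}

\noindent\emph{Proof of Theorem \ref{thm1}.}
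Consider the map $g\mapsto\cJ^*e^{-itL}(1-\Pi)g$. Composed with its adjoint, it is convolution with $G$, and $\|G\|\in L^1(\R)$ by Lemma \ref{free}. So this map is bounded from $\cH$ to $L^2(\R;\cK)$, and $\|F\|_{L^2(\R;\cK)}\lesssim\|f(0)\|$ in \eqref{rep}. By Proposition \ref{LAP} and Plancherel's theorem on the line $\im\om=\epsilon$,
\[
\|e^{-\epsilon t}(\phi-\phi_\infty)\|_{L^2(0,\infty;\cK)}\le C\|f(0)\|,
\]
uniformly in $\epsilon>0$. We let $\epsilon\to0$. Negative times are covered by the reversal $(f,\phi)\mapsto(\overline{f(-t,\ell,-\xi,v)},\overline{\phi(-t)})$, which only replaces $\cE$ by its complex conjugate. This proves the estimate in \eqref{st}.

If $f(0)\in D(A)$, then $\pa_tf$ is a solution with zero residual. Hence $\phi-\phi_\infty\in H^1(\R;\cK)$, and $\phi(t)\to\phi_\infty$. The general case follows by density, because $\|\phi(t)\|+\|\phi_\infty\|\lesssim\|f(0)\|$.

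For the last statement we argue as in Kato's smoothness theory \cite{Kato}. Let $f(0)$ lie in the singular spectral subspace of $A$ and be orthogonal to $\ker A$ for the free energy, so that $\phi_\infty=0$. For each $n\in\cK$, the function $(\phi(t),n)$ is the Fourier transform of a singular measure, and it belongs to $L^2(\R)$. It therefore vanishes. So $\phi\equiv0$ and $Mf=f$. By \eqref{lap}, $f(t)=e^{-itL}f(0)$, and $\Pi f(0)=0$. Consequently $f(0)$ has the same spectral measure for $A$ and for $L$.

On the range of $1-\Pi$, the operator $L$ is a direct integral of multiplications by $u_sv\nu$ with $\nu\ne0$. It is absolutely continuous there, by Fubini's theorem in $v$. Hence $f(0)=0$. \qed

\medskip
For a bounded operator-valued function $K$ on $[1,\infty)$, define its \emph{order} by
\[
\kappa(K)=\liminf_{t\to\infty}\big(-t^{-2/3}\log\|K(t)\|\big)\in[0,\infty].
\]

\begin{lemma}\label{lower}
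We have $\kappa(G)=\kappa_*$.
\end{lemma}

\begin{proof}
Lemma \ref{free} gives $\kappa(G)\ge\kappa_*$. Suppose that $\kappa(G)>\kappa_*$. Take the local maximum $\ell_*$ of Lemma \ref{mass}, and a small interval $U$ around it. Write
\[
\mathbf 1_Uj_s=j_s^\sharp+e_s,\qquad j_s^\sharp=\mathbf 1_U\,J_0(v\rho_s(\ell_*)).
\]
By \eqref{jint}, the $a$-th Taylor coefficient of $e_s$ is bounded by $C(|\ell-\ell_*|+|\xi|)R^{a-1}/(a-1)!$. By Lemma \ref{weight}, $e$ has every weight $\sigma<1/(2\vartheta)$. Lemma \ref{free} then shows that $G[e,\mathbf 1_Uj]$ and $G[j^\sharp,e]$ have order at least $(3/2)^{2/3}\kappa_*$. Hence
\[
G^\sharp:=G[j^\sharp,j^\sharp]=\mathbf 1_UG\mathbf 1_U-G[e,\mathbf 1_Uj]-G[j^\sharp,e]
\]
satisfies $\|G^\sharp(t)\|\le Ce^{-c|t|^{2/3}}$ for some $c>\kappa_*$.

Let $\phi\in\cK$ be supported in $U$ with $\|\phi\|=1$. View $\phi$ as an element of $\cY$, and let $\mathsf m_\phi$ be the spectral measure of $(1-\Pi)\phi$ for $P$. All negative moments of $\mathsf m_\phi$ are finite, by Lemma \ref{weight}. We have
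\[
(G^\sharp(t)\phi,\phi)=\sum_sw_s\int F^\sharp_s(u_s\nu t)\,d\mathsf m_\phi(\nu),\qquad F^\sharp_s(y)=\int J_0(v\rho_s(\ell_*))^2e^{-ivy}d\mu ,
\]
and $F^\sharp_s$ is an even Schwartz function.

The Taylor coefficients in $v^2$ of $J_0(v\rho_s(\ell_*))$ and of $e^{-v^2/2}$ alternate in sign. So no cancellation occurs in their product, and Fourier inversion gives, for $m\ge1$,
\[
-\int_\R y^{2m}F_s^\sharp(y)\,dy\ge\sqrt{2\pi}\,\frac{(2m)!}{2^{m-1}(m-1)!}\ge\frac{(2m)!}{2^mm!}.
\]
Keeping only the slowest species, we deduce that
\begin{equation}\label{mom}
\frac{(2m)!}{2^mm!}\int|u_*\nu|^{-2m-1}d\mathsf m_\phi(\nu)\le C\int_0^\infty t^{2m}e^{-ct^{2/3}}dt .
\end{equation}

Choose $\phi=\phi_\eta$ from Lemma \ref{mass} with $\eta=e^{-4m}$. Then $\mathsf m_\phi$ gives mass at least $e^{-2m+o(m)}$ to the set $|\nu|\le(\pi+o(1))/(2m\vartheta)$. By Stirling's formula, \eqref{mom} implies
\[
\Big(\frac{2m}{e}\Big)^{3m}\Big(\frac{\vartheta}{\pi u_*}\Big)^{2m}\le\Big(\frac{3m}{ec}\Big)^{3m}e^{o(m)} .
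\]
Letting $m\to\infty$ yields $c\le\frac32(\pi u_*/\vartheta)^{2/3}=\kappa_*$, a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm2}.}
For $m\in\fM$, let $K_m(t)$, $t>0$, be the kernel defined in Appendix \ref{wiener}, and write $\kappa(m)=\kappa(K_m)$. By \eqref{DG}, $K_\cD=-\pa_tG$. Proposition \ref{LAP} shows that $\cD^{-1}\in\fM$. Lemmas \ref{W} and \ref{lower} therefore give
\begin{equation}\label{Dinv}
\kappa(\cD^{-1})=\kappa(\cD)=\kappa(G)=\kappa_* .
\end{equation}

(1) Here $f(0)=\cJ''n$ for the amplitude $j''_s=e^{iv\beta_s\xi}j'_s$. By \eqref{rep},
\[
\wh{(\phi-\phi_\infty)}=\cD^{-1}\wh G[j,j'']\,n+\cD^{-1}\wh G\,(\phi_\infty-\phi(0)).
\]
Both multipliers belong to $\fM$. They have order at least $\kappa_*$, by \eqref{Dinv}, Lemma \ref{free} and Lemma \ref{W}(2). Since $\|\phi_\infty\|+\|\phi(0)\|\lesssim\|n\|$, this proves the bound for $t\ge1$. For $t\le1$ it follows from the conservation of free energy.

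(2) For the data \eqref{data} we have $\phi(0)=\phi_0$ and $g_0=\cJ n$, where $n=\Gamma^{-1}\Lambda\phi_0$. By \eqref{res}, $n+\phi_\infty=\cD_0^{-1}(1+\cE)n$. So \eqref{rep} gives
\[
S(t)=K_m(t)\,(1+\cE)\Gamma^{-1}\Lambda,\qquad m=\cD^{-1}\wh G\,\cD_0^{-1}\in\fM,
\]
and the factor $(1+\cE)\Gamma^{-1}\Lambda$ is invertible. By \eqref{DG}, $i\om m=\cD_0^{-1}-\cD^{-1}$. Hence $\pa_tK_m=K_{\cD^{-1}}$ for $t>0$. Lemma \ref{W}(1) and \eqref{Dinv} give $\kappa(S)=\kappa_*$.

Finally, for each rational $c>\kappa_*$ the family $e^{ct^{2/3}}S(t)$ is unbounded. By the Banach--Steinhaus theorem, $e^{ct^{2/3}}S(t)\phi_0$ is unbounded for all $\phi_0$ in a dense $G_\delta$ set. We intersect these countably many sets. \qed

\appendix

\section{Orbits near the separatrices}

Removing the critical levels from $\T\times[-1,1]$ leaves finitely many \emph{bands}. Each band is foliated by closed orbits, labelled by $\la$ in an interval. On it, $B^{-1}d\ell\,d\xi=\frac12d\tau\,d\la$, where $d\tau=|d\ell/\xi|$ is the time along $X$. At a local maximum $\ell_*$ of $B$ we write $\gamma(\ell_*)=(|B''|/2B)^{1/2}$.

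\begin{lemma}\label{period}
Let $\la$ tend to a critical level $\la_c$ within a band. Each crossing of a local maximum $\ell_*$ with $B(\ell_*)=1/\la_c$, and each reflection next to it, takes the time $\gamma(\ell_*)^{-1}\big|\log|\la-\la_c|\big|+O(1)$. The rest of the orbit takes a bounded time. Thus $\vartheta$ is the largest of the finitely many resulting sums of $\gamma(\ell_*)^{-1}$. If $B$ has a single local maximum, then $\vartheta=2/\gamma$.
\end{lemma}

\begin{proof}
Near $\ell_*$ use the Morse coordinate $y$ with $B=B(\ell_*)(1-y^2)$. Then $d\ell=(\gamma^{-1}+O(y))\,dy$ and $\xi^2=\epsilon+(1-\epsilon)y^2$, where $\epsilon=1-\la/\la_c$. For $\epsilon>0$ we integrate $d\ell/|\xi|$ over $|y|<y_0$. For $\epsilon<0$ we integrate twice from the turning point to $y_0$. Both integrals equal $\gamma^{-1}\big|\log|\epsilon|\big|+O(1)$.

Turning points at which $B'$ stays away from zero take a bounded time, and so do small oscillations around a non-degenerate minimum. With a single local maximum, a barely trapped orbit has two reflections and a barely passing orbit has one crossing.
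\end{proof}

\begin{lemma}\label{weight}
If $\sigma<1/(4\vartheta)$, then $\sup_\ell\int e^{2\sigma T}d\xi<\infty$. If $\sigma<1/(2\vartheta)$ and $U$ is a small neighborhood of a local maximum $\ell_*$, then
\[
\sup_{\ell\in U}\int(|\ell-\ell_*|+|\xi|)^2e^{2\sigma T}d\xi<\infty .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{period}, $e^{2\sigma T}\lesssim\sum_{\la_c}|\la-\la_c|^{-\alpha}$, with $\alpha<1/2$ in the first case and $\alpha<1$ in the second. With $x=1-\la_cB(\ell)$, we have
\[
|\la-\la_c|\sim|\xi^2-x|\ge\big||\xi|-\sqrt{|x|}\big|\,\big(|\xi|+\sqrt{|x|}\big).
\]
The right side is at least $(|\xi|-\sqrt{|x|})^2$, which proves the first claim. For $\ell\in U$, either $x\sim|\ell-\ell_*|^2$ or $|x|\sim1$. So $|\ell-\ell_*|+|\xi|\lesssim|\xi|+\sqrt{|x|}$, and each term of the second integrand is at most $C\big||\xi|-\sqrt{|x|}\big|^{-\alpha}$.
\end{proof}

\begin{lemma}\label{mass}
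There is a local maximum $\ell_*$ with the following property. For each small $\eta>0$ there is $\phi_\eta\in\cK$, of norm $1$ and supported in $|\ell-\ell_*|\le C\sqrt\eta$, such that
\[
\big\|\mathbf 1_{\{0<|P|\le\nu_\eta\}}\phi_\eta\big\|_\cY^2\gtrsim\frac{\sqrt\eta}{|\log\eta|^{3}},\qquad\nu_\eta=\frac{2\pi+o(1)}{\vartheta|\log\eta|}.
\]
\end{lemma}

\begin{proof}
Choose a band and a level $\la_c$ that attain $\vartheta$. Its orbits approach a local maximum $\ell_*$, say from the right. Consider those with $\eta<|\la-\la_c|<2\eta$. Their period is $T=\vartheta|\log\eta|+O(1)$. For a large fixed $K$, they satisfy $|\xi|\sim\sqrt\eta$ on $\ell_*+\sqrt\eta\,[K,4K]$. Put
\[
I_1=\ell_*+\sqrt\eta\,[K,2K],\qquad I_2=\ell_*+\sqrt\eta\,[3K,4K].
\]
The times needed to cross $I_1$, $I_2$ and the gap between them are all comparable to $1$.

Let $b_i(\la)=T^{-1}\oint e^{-2\pi i\tau/T}\mathbf 1_{I_i}\,d\tau$. On a passing orbit, $|b_i|\gtrsim T^{-1}$. On a trapped orbit, measure $\tau$ from a turning point. Then
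\[
b_i=\frac2T\int_{\tau(I_i)}\cos\frac{2\pi\tau}T\,d\tau,\qquad\tau(I_i)\subset[0,T/2].
\]
At least one of the two intervals $\tau(I_i)$ lies at distance $\gtrsim1$ from $T/4$. So $|b_1|+|b_2|\gtrsim T^{-2}$ in both cases. It follows that
\[
\sum_{i=1,2}\big\|\mathbf 1_{\{0<|P|\le\nu_\eta\}}\mathbf 1_{I_i}\big\|_\cY^2\gtrsim\int T\,(|b_1|^2+|b_2|^2)\,d\la\gtrsim\frac{\eta}{|\log\eta|^3}.
\]
Since $\|\mathbf 1_{I_i}\|^2\sim\sqrt\eta$, one of the two normalized indicator functions has the required property.
\end{proof}

\section{A Wiener-type lemma}\label{wiener}

The boundary value of $m\in\fM$ defines a bounded causal Fourier multiplier $\cT_m$ on $L^2(\R;\cK)$. It satisfies $\|\pa_\om^lm\|\le C_l|\om|^{-l}$. By the standard kernel estimate for such multipliers \cite[Ch.~VI, \S4.4]{Stein}, applied to matrix elements, the convolution kernel of $\cT_m$ agrees on $t>0$ with a smooth function $K_m$, and
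\begin{equation}\label{mikhlin}
\|\pa_t^lK_m(t)\|\le C_l\,t^{-1-l}.
\end{equation}
We write $\kappa(m)=\kappa(K_m)$. Part (3) below is a variant of known results on the decay of inverse matrices \cite{Jaf}, and its proof is the conjugation argument of Combes and Thomas \cite{CT}.

\begin{lemma}\label{W}
Let $m,m_1,m_2\in\fM$.
\begin{enumerate}
\item $\kappa(\pa_tK_m)=\kappa(K_m)$.
\item $\kappa(m_1m_2)\ge\min\{\kappa(m_1),\kappa(m_2)\}$.
\item If $m^{-1}\in\fM$, then $\kappa(m^{-1})=\kappa(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $K=K_m$. Fix an integer $p\geq1$ and $\chi\in C_c^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\dots,p-1$. Let $\chi_h=h^{-1}\chi(\cdot/h)$ for $0<h\le1$.

(1) By \eqref{mikhlin}, $\|K'(t)-K*\chi_h'(t)\|\le C_ph^p$ for $t\ge2$. Hence
\[
\|K'(t)\|\le C_p\Big(h^p+h^{-1}\sup_{|t'-t|\le1}\|K(t')\|\Big).
\]
Optimizing in $h$ and letting $p\to\infty$ gives $\kappa(K')\ge\kappa(K)$. The converse follows by integrating from infinity.

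For (2) and (3), identify $L^2(\R;\cK)$ with $\ell^2(\Z;L^2(0,1;\cK))$. Then $\cT=\cT_m$ is a block Toeplitz matrix $(\cT_{i-n})$ with $\cT_n=0$ for $n<0$. We claim that
\begin{equation}\label{block}
\kappa(m)=\liminf_{n\to\infty}\big(-n^{-2/3}\log\|\cT_n\|\big).
\end{equation}
The inequality $\le$ follows from $\|\cT_n\|\le\sup_{|t-n|\le1}\|K(t)\|$ for $n\ge2$. Conversely, for $t\ge4$ we have $\|K(t)-K*\chi_h*\chi_h(t)\|\le C_ph^p$. Pairing $\cT(\chi_h\phi)$ with $\chi_h(t-\cdot)\phi'$ for $\phi,\phi'\in\cK$ gives
\[
\|K*\chi_h*\chi_h(t)\|\le C_ph^{-1}\max_{|n-t|\le3}\|\cT_n\| .
\]
We optimize in $h$ and let $p\to\infty$ as before. This proves \eqref{block}. Part (2) now follows from the subadditivity of $n^{2/3}$.

(3) By symmetry it suffices to show that $\kappa(m^{-1})\ge c$ whenever $0<c<\kappa(m)$. For $\eta,Q>0$ put
\[
\theta(n)=\min\{\eta|n|,\ c|n|^{2/3},\ Q\}.
\]
This function is bounded and satisfies $|\theta(i)-\theta(n)|\le\theta(i-n)$. Therefore
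\[
\|e^{\theta}\cT e^{-\theta}-\cT\|\le\sum_{n\ge0}\big(e^{\theta(n)}-1\big)\|\cT_n\| .
\]
By \eqref{block} and dominated convergence, we can choose $\eta$, independently of $Q$, so that the right side is at most $\frac12\|\cT^{-1}\|^{-1}$. Then $\|e^\theta\cT^{-1}e^{-\theta}\|\le2\|\cT^{-1}\|$, and so $\|(\cT^{-1})_n\|\le2\|\cT^{-1}\|e^{-\theta(n)}$. We let $Q\to\infty$ and apply \eqref{block} to $m^{-1}$.
\end{proof}

\section{Proof of Corollary \ref{cor}}

By Theorem \ref{thm1}, the inner limit is $\phi_\infty$, and
\begin{equation}\label{resk}
\cD_0\phi_\infty=\cJ^*\Pi\cJ n,\qquad n=\frac{1-\Gamma}{\Gamma}=\rho^2+O(k^4).
\end{equation}
We have $\cD_0=\cE+(1-\Gamma)+\cJ^*(1-\Pi)\cJ$ and $j=1+iv\beta\xi+O(k^2v^2)$. Thus $(1-\Pi)\cJ1=iv(1-\Pi)(\beta\xi)+O(k^2)$ in $\cH$. Since $\int v\,d\mu=0$ and $\int v^2d\mu=3$,
\[
\|\cD_01\|=O(k^2),\qquad(\cD_01,1)=\langle\rho^2\rangle+3\|(1-\Pi)(\beta\xi)\|_\cY^2+O(k^3).
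\]

Write $\phi_\infty=a+\tilde\phi$ with $a$ constant and $\langle\tilde\phi\rangle=0$. Test \eqref{resk} against $\tilde\phi$ and use $\cD_0\ge\cE$. This gives $\|\tilde\phi\|\lesssim k^2(1+|a|)$. Testing against $1$ then yields
\[
a\,(\cD_01,1)=\langle\rho^2\rangle+O(k^3)+O(k^4|a|).
\]
Hence $\tilde\phi\to0$ as $k\to0$, and
\[
a\to\Big(1+\frac{3I^2\|(1-\Pi)(\xi/B)\|_\cY^2}{\langle|\nabla\psi|^2/B^2\rangle}\Big)^{-1}.
\]

It remains to compute this norm. We have $\|\xi/B\|_\cY^2=\frac13\langle B^{-2}\rangle$. The average $\Pi(\xi/B)$ vanishes on trapped orbits and equals $\pm\langle B/\sqrt{1-\la B}\rangle^{-1}$ on passing orbits. Therefore
\[
\|\Pi(\xi/B)\|_\cY^2=\frac12\int_0^{1/\max B}\frac{d\la}{\langle B/\sqrt{1-\la B}\rangle},
\]
so that $3\|(1-\Pi)(\xi/B)\|_\cY^2=Y$. \qed

\begin{thebibliography}{99}

\bibitem{BW} J. Bedrossian and F. Wang, \emph{The linearized Vlasov and Vlasov--Fokker--Planck equations in a uniform magnetic field}, J. Stat. Phys. 178 (2020).

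\bibitem{CT} J.-M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem{Des} B. Despr\'es, \emph{Scattering structure and Landau damping for linearized Vlasov equations with inhomogeneous Boltzmannian states}, Ann. Henri Poincar\'e 20 (2019).

\bibitem{DIIH} P. H. Diamond, S.-I. Itoh, K. Itoh and T. S. Hahm, \emph{Zonal flows in plasma---a review}, Plasma Phys. Control. Fusion 47 (2005), R35.

\bibitem{FHR} E. Faou, R. Horsin and F. Rousset, \emph{On linear damping around inhomogeneous stationary states of the Vlasov-HMF model}, J. Dynam. Differential Equations 33 (2021).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).

\bibitem{HM} M. Had\v zi\'c and M. Moreno, \emph{On absence of embedded eigenvalues and stability of BGK waves}, arXiv:2412.07025.

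\bibitem{HMKX} P. Helander, A. Mishchenko, R. Kleiber and P. Xanthopoulos, \emph{Oscillations of zonal flows in stellarators}, Plasma Phys. Control. Fusion 53 (2011), 054006.

\bibitem{Jaf} S. Jaffard, \emph{Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{Kato} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).

\bibitem{Lan} L. D. Landau, \emph{On the vibrations of the electronic plasma}, J. Phys. USSR 10 (1946).

\bibitem{LMZZ} H. Liu, N. Masmoudi, C. Zhai and W. Zhao, \emph{Linear damping and depletion in flowing plasma with strong sheared magnetic fields}, J. Math. Pures Appl. 158 (2022).

\bibitem{Mon} P. Monreal, I. Calvo, E. S\'anchez, F. I. Parra, A. Bustos, A. K\"onies, R. Kleiber and T. G\"orler, \emph{Residual zonal flows in tokamaks and stellarators at arbitrary wavelengths}, arXiv:1505.03000.

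\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).

\bibitem{Pen} O. Penrose, \emph{Electrostatic instabilities of a uniform non-Maxwellian plasma}, Phys. Fluids 3 (1960).

\bibitem{QCZ} Z. Qiu, L. Chen and F. Zonca, \emph{Collisionless damping of short wavelength geodesic acoustic modes}, Plasma Phys. Control. Fusion 51 (2009), 012001.

\bibitem{RP} E. Rodr\'iguez and G. G. Plunk, \emph{The zonal-flow residual does not tend to zero in the limit of small mirror ratio}, arXiv:2407.17824.

\bibitem{RH} M. N. Rosenbluth and F. L. Hinton, \emph{Poloidal flow driven by ion-temperature-gradient turbulence in tokamaks}, Phys. Rev. Lett. 80 (1998), 724.

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{SW} H. Sugama and T.-H. Watanabe, \emph{Collisionless damping of geodesic acoustic modes}, J. Plasma Phys. 72 (2006), 825.

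\bibitem{Wat} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Wed} R. Weder, \emph{Asymptotic stability of Bernstein--Greene--Kruskal (BGK) waves, Landau damping, and scattering theory}, arXiv:2606.16194.

\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and vorticity depletion for shear flows}, Ann. PDE 5 (2019).

\bibitem{WJD} N. Winsor, J. L. Johnson and J. M. Dawson, \emph{Geodesic acoustic waves in hydromagnetic systems}, Phys. Fluids 11 (1968), 2448.

\bibitem{XC} Y. Xiao, P. J. Catto and W. Dorland, \emph{Effects of finite poloidal gyroradius, shaping, and collisions on the zonal flow residual}, Phys. Plasmas 14 (2007).

\end{thebibliography}

\end{document}
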